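\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\pl}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\md}{\mathsf{d}}
\newcommand{\Xo}{X^{\circ}}
\newcommand{\Xt}{\tilde X}
\newcommand{\ot}{\tilde\omega}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\loc}{\mathrm{loc}}
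\newcommand{\vl}{\vec\lambda}

\title{\bf Convergence of the Donaldson heat flow for Higgs bundles on non-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be any compact Hermitian manifold and $(E,\theta)$ any twisted Higgs bundle over $X$. We prove that the connections and Higgs fields given by the Donaldson heat flow converge to the graded sheaf of the Harder-Narasimhan-Seshadri filtration, smoothly away from the singular set of that sheaf. Neither subsequences nor gauge transformations are needed. The Yang-Mills energy stays bounded, and it concentrates on the algebraic singular cycle. Convergence modulo gauge and the energy bound also hold for reflexive sheaves. This proves the Atiyah-Bott-Bando-Siu conjecture on all compact Hermitian manifolds.
\end{abstract}

\section{Introduction}

A holomorphic vector bundle over a compact K\"ahler manifold carries a Hermitian-Einstein metric precisely when it is polystable \cite{Don,UY}, and Li and Yau \cite{LY} removed the K\"ahler hypothesis. When no such metric exists, one can still run Donaldson's heat flow and ask for its limit. Atiyah and Bott \cite{AB} for curves, and Bando and Siu \cite{BS} in general, predicted that the limit is the double dual of the graded sheaf of the Harder-Narasimhan-Seshadri filtration. On K\"ahler manifolds this was confirmed by Daskalopoulos \cite{Das}, Daskalopoulos and Wentworth \cite{DW}, Jacob \cite{J2}, Sibley \cite{Sib}, and Li, Zhang and Zhang \cite{LZZ2}. Versions with a Higgs field are in \cite{LZ,PSZ,JZ}. Sibley and Wentworth \cite{SW} identified the bubbling set and its multiplicities.

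We work on an arbitrary compact connected Hermitian manifold $(X,\omega)$ of dimension $n$, and fix a Hermitian holomorphic bundle $V$ over $X$. A \emph{Higgs sheaf} is a torsion-free coherent sheaf $E$ with a morphism $\theta:E\to E\otimes V$. No integrability condition is imposed. For a metric $H$ on $E$ put
\[
K=K_H=i\Lambda F_H+[\theta,\theta^\dagger],
\]
where the commutator is contracted using the metric of $V$. We call $H$ Hermitian-Einstein if $K$ is a constant multiple of $I$. The Donaldson heat flow is
\begin{equation}\label{flow}
H^{-1}\dot H=-(K-\lambda I),\qquad H(0)=H_0,
\end{equation}
where $\lambda$ is the slope of $E$. The solution of $\dot\sigma=-\frac12\sigma(K-\lambda I)$, $\sigma_0=I$, is an isometry from $H(t)$ to $H_0$. It carries the Chern connection of $H(t)$ and the field $\theta$ to a pair $(A_t,\theta_t)$ on $(E,H_0)$, which satisfies
\begin{equation}\label{YMH}
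\pl_tA=\tfrac12(\db_A-\pl_A)K,\qquad \pl_t\theta=\tfrac12[\theta,K].
\end{equation}
For K\"ahler $\omega$ this is the Yang-Mills-Higgs flow.

Jacob \cite{J1} proved that if $\omega$ is Gauduchon and $(E,\theta)$ is a stable bundle, then \eqref{flow} converges along a sequence of times. The limiting metric had been found by elliptic methods in \cite{LT}. The flow on unstable bundles was studied by McNamara and Zhao \cite{MZ} and by Nie and Zhang \cite{NZ2}. The strongest results we know are those of Chen, Li, Zhang and Zhang \cite{CLZZ}, for $\theta=0$. They show that on a Gauduchon manifold the eigenvalues of $K$ tend to the Harder-Narasimhan slopes. They identify the subsequential limits modulo gauge when $\omega$ is also \emph{astheno-K\"ahler}, that is, $\pl\db\omega^{n-2}=0$. This condition makes the Chern-Weil bound for $\int|F|^2$ available, and they ask whether the energy is bounded without it.

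We answer this question and determine the limit with no hypothesis on $\omega$ or on $(E,\theta)$. Degrees are taken with respect to the Gauduchon metric conformal to $\omega$, normalized as in Section \ref{prelim}, where the probability measure $\mu$ is also defined. Choose a Harder-Narasimhan-Seshadri filtration
\begin{equation}\label{HNS}
0=E_0\subset E_1\subset\dots\subset E_l=E.
\end{equation}
Thus the $E_j$ are $\theta$-invariant, and the $Q_j=E_j/E_{j-1}$ are stable Higgs sheaves with slopes $\lambda_1\geq\dots\geq\lambda_l$. Let $\Gr=\bigoplus Q_j$, and let $Z$ be the set where $\Gr$ is not locally free. It is analytic, of codimension at least two.

\begin{theorem}\label{main}
Let $(E,\theta)$ be a Higgs bundle over a compact Hermitian manifold, and let $H_0$ be any smooth metric on $E$.
\begin{enumerate}
\item[(i)] As $t\to\infty$, the pair $(A_t,\theta_t)$ converges in $C^\infty_\loc(X\setminus Z)$, at a polynomial rate. The limit $(A_\infty,\theta_\infty)$ is isomorphic to $\bigoplus Q_j$ with a Hermitian-Einstein metric on each summand. In particular, its reflexive extension is $\Gr^{**}$.
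\item[(ii)] The energy $\int_X|F_{A_t}|^2\omega^n$ is bounded independently of $t$.
\item[(iii)] We have $\sup_U|F_{A_t}|\to\infty$ for every open set $U$ that meets $Z$. Moreover, as measures,
\[
|F_{A_t}|^2\frac{\omega^n}{n!}\ \longrightarrow\ |F_{A_\infty}|^2\frac{\omega^n}{n!}+8\pi^2\sum_W m_W\,[W]\wedge\frac{\omega^{n-2}}{(n-2)!}.
\]
Here $W$ runs over the codimension two components of $Z$, and $m_W$ is the length of $\Gr^{**}/\Gr$ at the generic point of $W$.
\item[(iv)] For $t\geq2$ we have $\ 0\leq\int_X|K|^2d\mu-\sum_j\lambda_j^2\rk Q_j\leq C(\log t)^2/t$.
\end{enumerate}
\end{theorem}

An example on a Hopf surface shows that (iv) is sharp up to the logarithm, and that the trajectory in (i) can have infinite length. When $X$ is K\"ahler and $Z$ is empty, convergence of the whole flow comes from the \L ojasiewicz inequality; see \cite{Rade}, and \cite{Lam} for finer asymptotics. When $Z$ is nonempty, convergence without gauge transformations appears to be new even for the Yang-Mills flow on a K\"ahler manifold.

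The conjecture of Bando and Siu concerns sheaves. Their flow starts from a metric that is smooth on a resolution of $E$, and we construct it in Proposition \ref{exist}. In this generality we prove convergence only modulo gauge.

\begin{theorem}\label{sheaf}
Let $(E,\theta)$ be a Higgs sheaf over a compact Hermitian manifold, and let $H(t)$ be a solution given by Proposition \ref{exist}. Then $\int|F_{H(t)}|^2\omega^n$ is bounded for $t\geq1$. Each $Q_j$ has a Hermitian-Einstein metric $H_j$ of finite energy. Over $X\setminus Z$ there are isometries $u_t:(E,H(t))\to\bigoplus(Q_j,H_j)$ under which the Chern connection and Higgs field converge in $C^\infty_\loc$ to those of the target as $t\to\infty$.
\end{theorem}

For $\theta=0$, singular Hermitian-Einstein metrics on stable reflexive sheaves were constructed by Pan \cite{Pan}, who left open whether their energy is finite when $n\geq3$. Theorem \ref{sheaf} settles this for smooth $X$.

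The proofs in the K\"ahler case begin with the energy bound and Uhlenbeck compactness. Here the energy bound is instead a consequence of a $C^0$ estimate. We introduce a family of model metrics on a resolution of \eqref{HNS}, and let $\rho(H)$ be the $L^1$ distance from $H$ to this family. We then prove a gap property: along a sequence of almost critical metrics, if $\rho$ is bounded at all, then it is asymptotically at most a fixed number $\rho_0$. By continuity in time, $\rho$ stays bounded along one well chosen solution. Since the flow does not increase distances, it stays bounded along every solution.

Several ingredients are borrowed. These are the degenerating metrics of \cite{BS}, Tsuji's logarithmic barrier \cite{Ts}, the perturbed equation of \cite{UY}, Simpson's construction of a destabilizing subsheaf \cite{Simp}, and the construction of almost critical metrics by shrinking extension classes \cite{DW,Sib}. In a special K\"ahler case, direct estimates away from $Z$ were obtained in \cite{LZZ1}.

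Section \ref{prelim} fixes notation and introduces metrics of logarithmic growth. Section \ref{heat} contains the basic estimates for the flow. In Section \ref{conv} we state the $C^0$ estimate and deduce both theorems from it. That estimate is proved in Section \ref{C0}.

\section{Preliminaries}\label{prelim}

Write $P=i\Lambda\pl\db$. By Gauduchon's theorem \cite{G} there is a positive function $\varphi$ for which $\Omega=\varphi\,\omega^{n-1}/(n-1)!$ is $\pl\db$-closed. We scale it so that $d\mu=\varphi\,\omega^n/n!$ has mass one. Then $\int Pu\,d\mu=0$ for smooth $u$. Integrals of functions are taken against $\mu$ unless stated otherwise, and $\|\cdot\|$ is the norm of $L^2(\mu)$. We set $\deg S=\int iF\wedge\Omega$, where $F$ is the curvature of a smooth metric on $\det S$. A Higgs sheaf is stable if every invariant subsheaf of smaller positive rank has smaller slope $\deg/\rk$. The constant in \eqref{flow} only multiplies $H(t)$ by $e^{\lambda t}$, so from now on the flow is $H^{-1}\dot H=-K$.

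Let $D''=(\db,\theta)$, $D'=(\pl_H,\theta^\dagger)$ and $\cD=(D',D'')$. They act on associated bundles as derivations. With $\theta_a$ the components of $\theta$ in a unitary frame of $V$, put
\[
\Box'=i\Lambda\db\pl_H+\sum\theta_a\theta_a^\dagger,\qquad \Box''=-i\Lambda\pl_H\db+\sum\theta_a^\dagger\theta_a .
\]
Direct computation gives
\begin{equation}\label{bochner}
\Box'-\Box''=K,\qquad P|f|^2=|\cD f|^2-\operatorname{Re}\langle(\Box'+\Box'')f,f\rangle .
\end{equation}
Along a path of metrics with $H^{-1}\dot H=\xi$ we therefore have
\begin{equation}\label{var}
\dot K=\Box'\xi,\qquad \Tr(\xi\,\Box'\xi)=|D''\xi|^2-\tfrac12P|\xi|^2 .
\end{equation}
Suppose $H=H'e^s$. Integrating along $H'e^{bs}$ gives (compare \cite{NZ1})
\begin{equation}\label{key}
\tfrac12P|s|^2=\cE(s)-\Tr\big((K_H-K_{H'})s\big),\qquad \cE(s)=\int_0^1|e^{bs/2}(D''s)e^{-bs/2}|_{H'}^2\,db .
\end{equation}
Since $\cE(s)\geq|\pl|s||^2$, the function $\langle s\rangle=(1+|s|^2)^{1/2}$ satisfies
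\begin{equation}\label{key2}
P\langle s\rangle\geq-\Tr\big((K_H-K_{H'})s\big)/\langle s\rangle .
\end{equation}
The space of Hermitian inner products has nonpositive curvature. We use two standard consequences, in which $J,J'$ are fixed metrics and $\xi=H^{-1}\dot H$:
\begin{equation}\label{npc}
\Tr\big(\xi\,\pl_t\log(J^{-1}H)\big)\geq|\xi|^2,\qquad |\log(J^{-1}H)-\log(J'^{-1}H)|_H\leq|\log(J^{-1}J')|_J .
\end{equation}

Let $\tau_k(B)$ be the sum of the $k$ largest eigenvalues of $B$. Define
\[
\md_k(H,H')=\tau_k(\log H^{-1}H'),\qquad \md(H,H')=\max\{\md_1(H,H'),\md_1(H',H)\}.
\]
Then $\md_k$ is $\md_1$ for the induced metrics on $\bigwedge^kE$, so it obeys the triangle inequality, and $\md$ is a pointwise distance. Convergence of metrics in $L^1$ refers to $\int\md$. We write $\vl$ for the diagonal matrix in which $\lambda_j$ occurs $\rk Q_j$ times.

Next we resolve singularities. The construction applies to any filtration by saturated invariant subsheaves. Put $\Xo=X\setminus Z$. By Hironaka's theorems there is a composition $\pi:\Xt\to X$ of blow-ups with smooth centres over $Z$ such that $\pi^{-1}(Z)$ is a divisor and all $\pi^*(E/E_j)/\text{torsion}$ are locally free. Thus $E|_{\Xo}$ extends to a Higgs bundle $\tilde E$ on $\Xt$, filtered by invariant subbundles with quotients $\tilde Q_j$. There are an effective divisor $Y$ with support $\pi^{-1}(Z)$ and a metric on $\cO(Y)$ such that $\psi=\log|s_Y|^2\leq-1$ and
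\[
\ot=C_0\pi^*\omega+i\pl\db\psi
\]
extends from $\Xo$ to a Hermitian metric on $\Xt$. If $Z$ is empty we take $\psi=-1$.

For $0\leq\ep\leq1$ let $\omega_\ep=\pi^*\omega+\ep\ot$ and $w_\ep=\Lambda_{\omega_\ep}\ot$, and write $w=w_0$. Uniformly in $\ep$,
\begin{equation}\label{barrier}
w_\ep\geq c>0,\qquad |P_\ep\psi-w_\ep|\leq C\ \text{ on }\Xo,\qquad \int\psi^2w_\ep\,\omega_\ep^n\leq C .
\end{equation}
A metric that is smooth over $\Xt$ has $|F|+|K|\leq Cw_\ep$ with respect to $\omega_\ep$.

\begin{definition}
A smooth metric $H$ on $E|_{\Xo}$ is \emph{tame} if $\md(H,H_0)\leq C|\psi|$ for a smooth metric $H_0$ on $\tilde E$. Tame metrics on the $Q_j$ are defined in the same way.
\end{definition}

By \L ojasiewicz's inequality, $|\psi|$ is comparable to $1+|\log\operatorname{dist}(\cdot,Z)|$. Tameness is unaffected by changing the resolution or by twisting with a multiple of $Y$.

The $\delta$-neighbourhood of $Z$ has volume $O(\delta^4)$. Choose cutoffs $\chi_\delta$ that vanish on it, equal $1$ outside the $3\delta$-neighbourhood, and satisfy $|\nabla^k\chi_\delta|\leq C\delta^{-k}$ for $k=1,2$. Then
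\begin{equation}\label{cut}
\int\psi^2\big(|\nabla\chi_\delta|+|\nabla\chi_\delta|^2+|\nabla^2\chi_\delta|\big)\leq C\delta^2|\log\delta|^2 .
\end{equation}

\begin{lemma}\label{remove}
Let $u$ be continuous on $\Xo\times[t_0,t_1]$ with $|u|\leq C\psi^2$. Suppose $(\pl_t-P)u\leq f$ weakly on $\Xo$, with $f$ integrable. Then this holds weakly on $X$, and $\int u(t_1)\leq\int u(t_0)+\iint f$. If $f$ is a constant $A\geq0$, then
\[
u(t_1)\leq C\int u_+(t_0)+A(t_1-t_0),
\]
where $C$ depends only on $(X,\omega)$ and $t_1-t_0$.
\end{lemma}

\begin{proof}
Multiply a test function by $\chi_\delta$ and use \eqref{cut}. For the two estimates, test against $1$ and against the heat kernel of $P$.
\end{proof}

We also apply this lemma to functions that do not depend on $t$.

\begin{lemma}\label{CW}
Let $H$ be tame with $K\in L^1$. The orthogonal projections $p\in W^{1,2}_\loc(\Xo)$ with $(I-p)D''p=0$ are exactly the projections onto saturated invariant subsheaves $S\subset E$, and
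\[
\deg S=\int\big(\Tr(Kp)-|D''p|^2\big).
\]
\end{lemma}

\begin{proof}
The regularity theorem of Uhlenbeck and Yau \cite{UY}, which is local, says that such a $p$ is the projection onto a saturated coherent subsheaf over $\Xo$. Ratios of its Pl\"ucker coordinates in a local meromorphic frame of $E$ extend across $Z$ by Levi's theorem. Hence the subsheaf extends to $X$.

Conversely, let $S$ be given. Off an analytic set of codimension two, the induced metric on $\det S$ has $i\Lambda F=\Tr(Kp)-|D''p|^2$. It is $e^u$ times a smooth metric, where $u$ grows at most logarithmically. Integrating against cutoffs for that analytic set gives the formula, and shows that $D''p\in L^2$.
\end{proof}

In particular, among invariant subsheaves of a given rank, a sequence maximizing the degree has a weak $W^{1,2}_\loc$ limit which is a maximizer. This is Bruasse's argument \cite{Br}. Taking $E_1$ of maximal slope and minimal rank, and repeating, produces \eqref{HNS}.

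\begin{lemma}\label{higgs}
Every metric satisfies $P|\theta|^2\geq c|\theta|^4-C(1+|K|^2)$. The constants are independent of the metric, and can be kept when $\omega$ is replaced by $\omega_\ep$.
\end{lemma}

\begin{proof}
Put $M=[\theta,\theta^\dagger]$. The Bochner formula gives $P|\theta|^2\geq|M|^2-|K||M|-C|\theta|^2$, so it suffices to show $|\theta|^2\leq C(1+|M|)$. Traces of words in the $\theta_a$ are components of holomorphic sections of powers of $V$ over $X$, and do not depend on the metric. If the inequality failed, rescaling would give a nonzero tuple of matrices with $M=0$ and all such traces zero. These matrices generate a nilpotent algebra, so they have a common kernel. The projection $p$ onto it satisfies $|[\theta,p]|^2=\Tr(Mp)=0$. Its orthogonal complement is therefore invariant and nonzero, and so contains a common null vector. This is a contradiction.
\end{proof}

\section{The Donaldson heat flow}\label{heat}

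We begin with a form of Donaldson's distance decreasing property \cite{Don}.

\begin{lemma}\label{compare}
For families of metrics $H,H'$ put $R=H^{-1}\dot H+K_H$ and $R'=H'^{-1}\dot H'+K_{H'}$. Then, in the barrier sense and weakly,
\[
(\pl_t-P)\,\md_k(H,H')\leq\tau_k(R')+\tau_k(-R),\qquad (\pl_t-P)\,\md(H,H')\leq|R|+|R'| .
\]
\end{lemma}

\begin{proof}
By passing to $\bigwedge^kE$ it suffices to treat $\md_1$. Fix a point and a time, and scale $H'$ by a constant so that $h=H^{-1}H'$ has largest eigenvalue $1$ there. Extend a corresponding unit eigenvector to a holomorphic section $v$ with $\pl_Hv=0$ at the point. Then $u=\log|v|^2_{H'}-\log|v|_H^2$ touches $\md_1$ from below, and at the point
\[
(\pl_t-P)u\leq\langle(H'^{-1}\dot H'+i\Lambda F_{H'})v,v\rangle_{H'}-\langle(H^{-1}\dot H+i\Lambda F_H)v,v\rangle_H .
\]
The $H'$-adjoint of $\theta$ is $h^{-1}\theta^\dagger h$. Since $h\leq I$ and $hv=v$, we have $|\theta v|_{H'}\leq|\theta v|_H$ and $|h^{-1}\theta^\dagger hv|_{H'}\geq|\theta^\dagger v|_H$. So inserting the Higgs terms can only increase the right side. This proves the barrier inequality. The weak inequality follows because $\md_1$ is locally the supremum of a compact family of smooth functions, hence semiconvex.
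\end{proof}

The next lemma is a local version of the gradient estimate used in \cite{J1}.

\begin{lemma}\label{local}
Let the positive Hermitian matrix $H$ solve
\[
H^{-1}\dot H=g^{p\bar q}\pl_{\bar q}(H^{-1}\pl_pH)-B(z,H)
\]
on a parabolic cylinder of radius $\varrho\leq1$, with $g$ and $B$ smooth. Suppose that $\varrho^{-1}$, $H^{\pm1}$, $g^{\pm1}$, $\pl g$, and the values of $B$ and its first derivatives, are bounded by $R\geq2$. Then $|\pl H|\leq R^C$ on the half cylinder, where $C$ depends only on the dimensions. On smaller cylinders all derivatives of $H$ are bounded in terms of $R$ and the derivatives of $g$ and $B$. For smooth initial data, bounds hold up to the initial time.
\end{lemma}

\begin{proof}
Let $T_k=H^{-1}\pl_kH$ and $|T|^2=\sum|T_k|_H^2$. We have $\dot T_k=\nabla_k(H^{-1}\dot H)$ and $\nabla_k\pl_{\bar q}T_p=\nabla_p\pl_{\bar q}T_k$. Hence
\[
\dot T_k=g^{p\bar q}\nabla_p\pl_{\bar q}T_k+(\pl_kg^{p\bar q})\pl_{\bar q}T_p-\nabla_kB .
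\]
In $(\pl_t-P)|T|^2$ the curvature enters only through $H^{-1}\dot H+i\Lambda F=-B$. Therefore
\[
(\pl_t-P)|T|^2\leq-\tfrac12|\nabla T|^2+R^C(1+|T|^2),\qquad (\pl_t-P)\Tr H\leq-R^{-C}|T|^2+R^C .
\]
Apply the maximum principle to $\zeta^2|T|^2+R^{C'}\Tr H$, with $\zeta$ a cutoff and $C'$ large. This bounds $T$. Now $\dot H-PH$ is bounded, and the parabolic $L^p$ and Schauder estimates give the rest.
\end{proof}

For a bundle on a compact Hermitian manifold, Lemma \ref{compare} gives $\md(H(t),H_0)\leq Ct$. By Lemma \ref{local} the flow then exists for all time. We also need singular initial data.

\begin{proposition}\label{exist}
Let $H'$ be a tame metric with $K'=K_{H'}\in L^1$. There is a unique solution $H(t)$ on $\Xo\times(0,\infty)$ that is tame locally uniformly in $t$ and tends to $H'$ in $L^1$ as $t\to0$. It satisfies $\int\md(H(t),H')\leq t\int|K'|$. For $t\geq1$ and $a\in\mathbb R$,
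\[
|K|\leq C\int|K'|,\qquad \tau_k(K)\leq a+C\int(\tau_k(K')-a)_+,
\]
with $C$ depending only on $(X,\omega)$ and $\rk E$. If $E$ is locally free, $H(t)$ is smooth on $X$ for $t>0$.
\end{proposition}

\begin{proof}
By Lemmas \ref{remove} and \ref{compare}, the $L^1$ distance between two such solutions is nonincreasing. This gives uniqueness.

First let $H'$ be smooth on $\tilde E$, and solve the flow on $(\Xt,\omega_\ep)$. For large $N$, \eqref{barrier} gives $(\pl_t-P_\ep)(\md(H_\ep,H')+N\psi)\leq C$ on $\Xo$. This function tends to $-\infty$ along $Y$, so $\md(H_\ep,H')\leq Ct+N|\psi|$. Lemma \ref{local} provides a limit as $\ep\to0$.

In general write $H'=H_0e^s$, with $H_0$ smooth on $\tilde E$, and smooth on $X$ if $E$ is locally free. The metrics $H_0e^{\chi_\delta s}$ tend to $H'$ in $L^1$. By Lemmas \ref{remove} and \ref{compare}, the solutions they generate are uniformly Cauchy on $\Xo\times[t_0,\infty)$ for each $t_0>0$. Their limit is $H(t)$, and it is smooth by Lemma \ref{local}.

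Comparing the approximating solutions with the constant family $H'$ gives, in the limit,
\[
\int\md(H(b),H')\leq b\int|K'|,\qquad \int\big(\md_k(H(b),H')-ab\big)_+\leq b\int(\tau_k(K')-a)_+ .
\]
The function $(\md_k(H(t+b),H(t))-ab)_+$ is a subsolution of the heat equation. For $t\geq1$ it is therefore at most $Cb\int(\tau_k(K')-a)_+$. Divide by $b$ and let $b\to0$. The same argument with $\md$ bounds $|K|$.
\end{proof}

The following elliptic result converts $C^0$ bounds into energy bounds.

\begin{proposition}\label{resolvent}
Let $\kappa>0$ and let $J$ be tame. The equation $K_H+\kappa\log(J^{-1}H)=0$ has a unique tame solution. Suppose $H'$ is a tame metric that is smooth on some Higgs bundle over $\Xt$ extending $E|_{\Xo}$, and
\[
|F_{H'}|_{\ot}+|\theta|_{H'}\leq M,\qquad \md(J,H')\leq M|\psi| .
\]
Then $\int|F_H|^2\omega^n\leq C(\kappa,M)$.
\end{proposition}

\begin{proof}
If $H$ and $He^s$ are tame solutions, \eqref{key} and \eqref{npc} give $\frac12P|s|^2\geq\kappa|s|^2$. So $s=0$ by Lemma \ref{remove}.

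For existence, write $J=H'e^\eta$ and put $J_\ep=H'e^{\chi_\ep\eta}$. On $(\Xt,\omega_\ep)$ consider the flow $H^{-1}\dot H=-\Phi$, where $\Phi=K+\kappa\log(J_\ep^{-1}H)$. By \eqref{var} and \eqref{npc}, $(\pl_t-P_\ep)|\Phi|^2\leq-2\kappa|\Phi|^2$. Thus $\Phi$ decays exponentially, and by Lemma \ref{local} the flow converges to a smooth solution $H_\ep=H'e^s$ of $\Phi=0$.

By \eqref{npc}, for this solution
\[
-\Tr\big((K_{H_\ep}-K_{H'})s\big)\geq\kappa|s|^2-C(|\psi|+w_\ep)|s| .
\]
For large $N$, \eqref{key2} and \eqref{barrier} then give $P_\ep(\langle s\rangle+N\psi)\geq\kappa(\langle s\rangle+N\psi)-C$. The maximum principle yields
\begin{equation}\label{logb}
|s|+|K_{H_\ep}|\leq C|\psi| .
\end{equation}
By Lemma \ref{local}, a subsequence of the $H_\ep$ converges on $\Xo$ to a tame solution $H$.

By Fatou's lemma it remains to bound the energy of $H_\ep$ on $(\Xt,\omega_\ep)$. We have $d\omega_\ep=(1+C_0\ep)\pi^*d\omega$ and $\omega_\ep\geq\pi^*\omega$, so the forms $\pl\db\omega_\ep^k$ are uniformly bounded with respect to $\omega_\ep$. In particular $|\int P_\ep u\,\omega_\ep^n|\leq C\int|u|\,\omega_\ep^n$. Integrating \eqref{key} and Lemma \ref{higgs}, and using \eqref{barrier} and \eqref{logb}, we get
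\[
\int\big(\cE(s)+|\theta|^4_{H_\ep}+|\Lambda_{\omega_\ep}F_{H_\ep}|^2\big)\omega_\ep^n\leq C .
\]
This suffices if $n=1$. For $n\geq2$ recall that
\begin{equation}\label{HR}
\Tr(F\wedge F)\wedge\frac{\omega_\ep^{n-2}}{(n-2)!}=\big(|F|^2-|\Lambda_{\omega_\ep}F|^2\big)\frac{\omega_\ep^n}{n!}.
\end{equation}
Differentiating along $H'e^{bs}$ gives the Bott-Chern formula $\Tr F_{H_\ep}^2-\Tr F_{H'}^2=2\db\pl\beta$, where
\[
\beta=\Tr(sF_{H'})-\int_0^1(1-b)\Tr(\db s\wedge\pl_{H'e^{bs}}s)\,db .
\]
Since $|\beta|\leq C(|\psi|w_\ep+\cE(s))$, the integral of $\beta\wedge\pl\db\omega_\ep^{n-2}$ is bounded. So is that of $\Tr F_{H'}^2\wedge\omega_\ep^{n-2}$. Integrating \eqref{HR} finishes the proof.
\end{proof}

\begin{corollary}\label{energy}
With $H'$ as above, any metric $H$ on $\Xo$ with $|K_H|\leq M$ and $\md(H,H')\leq M|\psi|$ has $\int|F_H|^2\omega^n\leq C(M)$.
\end{corollary}

\begin{proof}
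Take $\kappa=1$ and $J=He^{K_H}$. The unique tame solution is $H$ itself.
\end{proof}

\section{Convergence properties of the flow}\label{conv}

In this section we deduce Theorems \ref{main} and \ref{sheaf} from the next proposition. Its proof, given in Section \ref{C0}, uses only Sections \ref{prelim} and \ref{heat}.

\begin{proposition}\label{central}
Each $Q_j$ has a tame metric $H_j$ with $K=\lambda_jI$, which extends smoothly to the locally free locus of $Q_j^{**}$. Put $H_\infty=\bigoplus H_j$. There is a Higgs bundle $(G,D''_G)$ on $\Xt$, equal to $\Gr$ over $\Xo$ and with a smooth tame metric $H_G$, for which the following hold.
\begin{enumerate}
\item[(a)] Let $H(t)$ be a solution as in Proposition \ref{exist}. For $t\geq1$ there are smooth filtered isomorphisms $g_t:E\to G$ over $\Xo$, acting on each $Q_j$ by a constant $c_j(t)>0$, such that
\[
\md\big((g_t)_*H(t),H_G\big)\leq C|\psi|,\qquad (g_t)_*H(t)\to H_\infty\ \text{ in }C^\infty_\loc(\Xo).
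\]
Moreover, $g_tD''g_t^{-1}-D''_G$ extends to $\Xt$, is bounded in $C^\infty(\Xt)$, and tends to zero there.
\item[(b)] Suppose $E$ is locally free and $H_0$ is smooth on $X$. For $0<\ep<\frac12$ there is a smooth metric $H^\ep$ on $X$ with $|K|\leq C$, $\md(H^\ep,H_0)\leq C|\log\ep|$, and $\tau_k(K)\leq\tau_k(\vl)+C\ep$ for all $k$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{sheaf}]
Corollary \ref{energy}, with $H'=g_t^*H_G$, bounds the energy of $H(t)$. It also shows that each $H_j$ has finite energy.

Write the metric induced by $H(t)$ on $Q_j$ as $c_j^2H_je^{s_j}$. By (a), $|s_j|\leq C|\psi|$. Let $u_t$ be the $H(t)$-orthogonal splitting $E\to\bigoplus Q_j$ followed by $\bigoplus c_je^{s_j/2}$. It is an isometry onto $(G,H_\infty)$. The automorphism $u_tg_t^{-1}$ is upper triangular with positive diagonal blocks, so it is the block Cholesky factor of $(g_t)_*H(t)$ relative to $H_\infty$. Hence it tends to $I$ in $C^\infty_\loc$, and so does the difference
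\[
b_t=u_tD''u_t^{-1}-D''_G
\]
to zero. The Chern connections converge as well, since $u_t$ is an isometry.
\end{proof}

For the rest of this section $E$ is a bundle and $H_0$ is smooth. Part (ii) of Theorem \ref{main} is already proved. Let $p_j$ be the $H(t)$-orthogonal projection onto $E_j$, and put
\[
\Psi=\sum\lambda_j(p_j-p_{j-1}),\qquad e(t)=\|K\|^2-|\vl|^2 .
\]
Lemma \ref{CW} says that $\int\Tr((K-\Psi)p_j)=\|D''p_j\|^2$, which vanishes for $j=l$. Since the $\lambda_j$ are nonincreasing, summation by parts gives $\int\Tr((K-\Psi)\Psi)\geq0$. Together with \eqref{var} this shows
\begin{equation}\label{defect}
\|K-\Psi\|^2\leq e,\qquad \|D''p_j\|^2\leq Ce^{1/2},\qquad \dot e=-2\|D''K\|^2=-\|\cD K\|^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(iv)]
Fix a large $T$ and take $H^\ep$ from (b), with $\ep=1/T$. Let $x_1\geq\dots\geq x_r$ be the eigenvalues of its $K$, and set $x_{r+1}=0$. Then
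\[
|K|^2-|\vl|^2\leq2\sum_{k=1}^r(x_k-x_{k+1})\big(\tau_k(K)-\tau_k(\vl)\big).
\]
The terms with $k<r$ are at most $C\ep$. The function $\tau_r(K)-\tau_r(\vl)$ is at most $C\ep$ and has mean zero, so its $L^1$ norm is $O(\ep)$. Thus $e\leq C/T$ for $H^\ep$.

Join $H^\ep$ to $H_0$ by a geodesic with parameter $b\in[0,1]$. Run the flow from each of its points to obtain $H_b(t)$ and $e_b(t)$. Let $\xi=H^{-1}\pl_bH$. By \eqref{var},
\[
\pl_t\|\xi\|^2=-2\|D''\xi\|^2,\qquad \pl_be=2\int\Tr(K\,\Box'\xi).
\]
The first identity gives $\|\xi\|^2+\int_0^\infty\|D''\xi\|^2dt\leq C(\log T)^2$. Integrating by parts in the second produces a torsion term. Because $\pl\db\Omega=0$, it can be rewritten as
\[
\int\Tr(K\pl_H\xi)\wedge\db\Omega=-\int\Tr(\xi\,\pl_HK)\wedge\db\Omega .
\]
Hence $|\pl_be|\leq C\|D''K\|(\|D''\xi\|+\|\xi\|)$. For $0\leq a\leq1$ it follows that
\[
\frac d{db}\,e_b(a+bT)=\pl_be-2T\|D''K\|^2\leq\frac CT\big(\|D''\xi\|^2+\|\xi\|^2\big).
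\]
Integrate over $a$ and $b$. Since $e$ is nonincreasing in time, we obtain $e_1(T+1)\leq e_0(0)+C(\log T)^2/T$.
\end{proof}

This rate is nearly optimal. On the Hopf surface $(\mathbb C^2\setminus0)/(z\sim2z)$ take $\omega=|z|^{-2}i\pl\db|z|^2$ and $a=\db\log|z|^2$. Then $|a|^2=i\Lambda\pl a=1$. Let $\theta=0$ and $\db_A=\db+Na$, where $N\neq0$ is a constant nilpotent $2\times2$ matrix. This is an extension of $\cO$ by $\cO$, with $K=N+N^\dagger+[N,N^\dagger]$. The flow \eqref{YMH} reads $\dot N=\frac12[N,K]$, which gives $\frac d{dt}|N|^2=-2|N|^4$. Thus $e=2|N|^2+2|N|^4\sim1/t$ and $\|\cD K\|\sim1/t$. In particular the trajectory has infinite length, so (i) cannot be proved by integrating the speed.

\begin{proof}[Proof of Theorem \ref{main}(i)]
We work with the pairs $(A_t,\theta_t)$ and regard $u_t$ as an isometry on $(E,H_0)$. Let $T$ be large and $t\in[T,2T]$. We will show that on compact subsets of $\Xo$, for every $k$,
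\begin{equation}\label{cauchy}
|A_t-A_T|_{C^k}+|\theta_t-\theta_T|_{C^k}=O(T^{-1/11}).
\end{equation}
The exponent is not optimized. Summing over dyadic intervals then gives convergence at this rate. Since also $b_t\to0$, the $u_t$ are then bounded in $C^\infty_\loc$, and a subsequential limit identifies $(A_\infty,\theta_\infty)$ with $(G,H_\infty)$.

\smallskip
\emph{Step 1: rough bounds.} By (iv) and \eqref{defect},
\begin{equation}\label{length}
\int_T^{2T}\|\cD K\|^2dt\leq\frac{C(\log T)^2}T,\qquad \int_T^{2T}\|\cD K\|\,dt\leq C\log T .
\end{equation}
In the gauge $u_t$ the pairs are bounded in $C^\infty_\loc$. So interpolation gives $|\nabla_{A_t}^k\cD K|\leq C\|\cD K\|^{1-\gamma}$ on compact subsets of $\Xo$, for all $k$ and $0<\gamma<1$. Integrate \eqref{YMH}, using \eqref{length} and induction on $k$. It follows that every local $C^k$ norm of $(A_t,\theta_t)$ is $O(t^\gamma)$ for every $\gamma>0$.

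The off-diagonal part of $b_t$ is bounded by $\sum|D''p_j|$. Its diagonal blocks are $-(D''e^{s_j/2})e^{-s_j/2}$, of norm at most $\cE(s_j)^{1/2}$. By the Gauss-Codazzi equations and \eqref{defect}, the induced metric on $Q_j$ has $\int|K-\lambda_jI|\leq Ce^{1/2}$. Integrate \eqref{key} for $s_j$ against $\chi=\chi_{1/T}$, and use $|s_j|\leq C|\psi|$ and \eqref{cut}. This gives
\begin{equation}\label{bsmall}
\|\chi b_t\|^2+\|d\chi\|^2\leq CT^{-1/2}(\log T)^2\leq\ep^2,\qquad \ep:=T^{-1/5}.
\end{equation}

\emph{Step 2: almost parallel homomorphisms.} Equip $\Hom(E,E)$ with $(A_T,\theta_T)$ on the source and $(A_t,\theta_t)$ on the target. Let $\cL_t=\Box'+\Box''$ on this bundle, and give $W^{1,2}$ the norm $\|f\|+\|\cD f\|$. By \eqref{bochner} and integration by parts,
\[
\operatorname{Re}\langle\cL_tf,f\rangle_{L^2}=\|\cD f\|^2,\qquad \|\cL_tf\|_{W^{-1,2}}\leq C\|\cD f\| .
\]
Let $\mathfrak a$ be the finite dimensional space of endomorphisms of $(G,H_\infty)|_{\Xo}$ killed by $\cD$. Put $\cN=\{\chi u_t^{-1}au_T:a\in\mathfrak a\}$. By \eqref{bsmall}, $\|\cD f\|\leq C\ep\|f\|$ on $\cN$.

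We claim that $\|\cD f\|\geq c\|f\|$ on the $L^2$-orthogonal complement $\cN^\perp$, for large $T$. Otherwise, along a sequence $T\to\infty$, there are unit vectors $f\in\cN^\perp$ with $\|\cD f\|\to0$. By Kato's inequality, $|f|\to1$ in $L^2(X)$. The sections $u_tfu_T^{-1}$ are bounded in $W^{1,2}_\loc(\Xo)$, so a subsequence converges in $L^2(X)$. The limit is a unit vector in $\mathfrak a$ orthogonal to $\mathfrak a$, which is absurd.

Let $q$ be the orthogonal projection onto $\cN$, and let $\Gamma$ be the circle $|z|=c^2/2$. The operator $\cL_t(1-q)-z$ is block triangular on $\cN\oplus\cN^\perp$. One diagonal block is $-z$, and the other is uniformly coercive on and inside $\Gamma$. So on $\Gamma$ its inverse is uniformly bounded from $W^{-1,2}$ to $W^{1,2}$, and the contour integral of the inverse has range in $\cN$.

The remaining term $\cL_tq:W^{1,2}\to W^{-1,2}$ has norm $O(\ep)$. By a Neumann series, $R(z)=(\cL_t-z)^{-1}$ exists on $\Gamma$ and differs from the previous inverse by $O(\ep)$. The spectral projection $\Pi_t=-\frac1{2\pi i}\oint_\Gamma R(z)\,dz$ therefore satisfies
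\begin{equation}\label{range}
\|\cD f\|\leq C\ep\|f\|\qquad\text{for }f\in\operatorname{im}\Pi_t .
\end{equation}
By \eqref{bochner} and Kato's inequality, $|e^{-b\cL_t}f|\leq e^{2bP}|f|$. The identity
\[
R(z)=\int_0^1e^{-b(\cL_t-z)}db+e^ze^{-\cL_t/2}R(z)e^{-\cL_t/2}
\]
now gives uniform bounds for $R(z):L^1\to L^1$ on $\Gamma$, and for $\Pi_t:L^1\to L^\infty$.

\smallskip
\emph{Step 3: the range of $\Pi_t$ moves slowly.} Differentiating by means of \eqref{YMH}, we find
\[
\dot\cL_tf=\tfrac12(\Box''K-\Box'K)f+O(|\cD K||\cD f|).
\]
The first term vanishes, since $\Box'K-\Box''K=[K,K]=0$. We have $\dot\Pi_t=\frac1{2\pi i}\oint R\dot\cL_tR\,dz$, and $R(z)$ preserves $\operatorname{im}\Pi_t$. So Step 2 gives
\[
\|\dot\Pi_tf\|_{L^1}\leq C\ep\|\cD K\|\,\|f\|_{L^1}\qquad\text{for }f\in\operatorname{im}\Pi_t .
\]
Solve $\dot f_t=\dot\Pi_tf_t$ with $f_T=I\in\ker\cL_T$. Then $f_t\in\operatorname{im}\Pi_t$, because $y=(1-\Pi_t)f_t$ solves $\dot y=-\dot\Pi_ty$ with $y(T)=0$. This is Kato's transport of spectral subspaces \cite{Kato}. By \eqref{length}, \eqref{range} and Gronwall's inequality,
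\[
\|f_t-I\|_{L^1}\leq C\ep\log T,\qquad \|\cD f_t\|\leq C\ep .
\]
The components of $\cD I$ are $A_t-A_T$, $\theta_t-\theta_T$ and $\theta_t^\dagger-\theta_T^\dagger$. For a fixed cutoff $\zeta$ with compact support in $\Xo$, Step 1 gives
\[
\int\zeta|\cD I|^2=\langle\cD f_t,\zeta\cD I\rangle_{L^2}-\langle f_t-I,\cD^*(\zeta\cD I)\rangle_{L^2}=O(T^{\gamma-1/5})
\]
for every $\gamma>0$. Interpolating with the bounds of Step 1 proves \eqref{cauchy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $x\in Z$. Some $E/E_j$ is not locally free at $x$, so the local section $v$ of $\bigwedge^{\rk E_j}E$ defined by $\det E_j$ vanishes at $x$. Its zero set has codimension at least two. Thus
\[
P\log|v|^2=|D''p_j|^2-\Tr(Kp_j)
\]
as distributions. Suppose $|F|\leq M$ near $x$ along a sequence $t\to\infty$. Then $\log|v|^2+CM|z|^2$ is plurisubharmonic, with Lelong number at least one at $x$. Hence, for small $\varrho$,
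\[
c\varrho^{2n-2}\leq\|D''p_j\|^2+C(M+1)\varrho^{2n}.
\]
By \eqref{defect} and (iv), this fails if we let $t\to\infty$ and then $\varrho\to0$. This proves the first assertion.

For the second we may assume $n\geq2$. By (ii), the closed forms $\Tr F_{A_t}^2$ have bounded mass. Let $\Theta$ be a weak limit as $t\to\infty$. The form $\Tr F_{A_\infty}^2$ is integrable, and is smooth and closed off the singular set of $\Gr^{**}$, which has complex codimension at least three. Its differential is thus a flat current of dimension $2n-5$ supported in real dimension at most $2n-6$. Such a current vanishes \cite[4.1.20]{Fed}. So $\Theta-\Tr F_{A_\infty}^2$ is a closed $(2,2)$-current of order zero supported on $Z$. By the support theorem \cite[III.2]{Dem} it equals $\sum c_W[W]$ for constants $c_W$.

As in \cite{SW}, we compute $c_W$ on slices. Near a general point of $W$ choose coordinates $(z',z'')\in B\times B''\subset\mathbb C^2\times\mathbb C^{n-2}$ with $Z=\{z'=0\}$. The reflexive sheaves $E_j$ and $Q_j^{**}$ are locally free there. On a slice $B\times\{z''\}$, the map $u_t$ identifies $E$ with $\Gr^{**}$ near $\pl B$, in the homotopy class of any splitting of the filtration. The two connections become $C^\infty$-close there. By Chern-Weil theory, locally uniformly in $z''$,
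\[
\int_B\big(\Tr F_{A_t}^2-\Tr F_{A_\infty}^2\big)\longrightarrow8\pi^2\operatorname{ch}_2\big([\Gr^{**}]-[E]\big),
\]
where the difference class lies in the relative K-theory of $(B,\pl B)$. This class is the sum of the classes of the complexes $E_{j-1}\to E_j\to Q_j^{**}$. On a general slice these complexes resolve the finite length sheaves $(Q_j^{**}/Q_j)|_B$. The number $\operatorname{ch}_2$ of a resolution of a finite length sheaf is its length \cite{AH}. Hence $c_W=8\pi^2m_W$, independently of the subsequence.

Finally, $\theta_t$ is bounded by Lemma \ref{higgs} and the maximum principle. So $|\Lambda F_{A_t}|^2$ is bounded, and it converges in $L^1$. The assertion now follows from \eqref{HR} for $\omega$.
\end{proof}

\section{The $C^0$ bound from the filtration}\label{C0}

It remains to prove Proposition \ref{central}. We first construct the metrics $H_j$, by applying the next lemma to $S=Q_j^{**}$. For $\theta=0$ see also \cite{Pan}.

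\begin{lemma}\label{HE}
A stable Higgs sheaf $S$ of slope $\lambda$ has a tame metric on its locally free locus with $K=\lambda I$.
\end{lemma}

\begin{proof}
Use a resolution of $S$ with the trivial filtration, and a metric $H_0$ smooth on it. Put $K_0=K_{H_0}-\lambda I$. Proposition \ref{resolvent}, with $J=e^{\lambda/\kappa}H_0$, gives tame metrics $H_0e^s$ with $K=\lambda I-\kappa s$. By \eqref{key2} and \eqref{barrier}, $P(\langle s\rangle+N\psi)\geq-C$, with $N$ and $C$ independent of $\kappa$. Lemma \ref{remove}, Lemma \ref{CW}, and integration of \eqref{key} against cutoffs give respectively
\[
|s|\leq C(1+\|s\|)+N|\psi|,\qquad \int\Tr s=0,\qquad \int\big(\cE(s)+\Tr(K_0s)\big)\leq0 .
\]
If $\|s\|$ is bounded along some sequence $\kappa\to0$, Lemma \ref{local} gives the required metric.

Otherwise we argue as in \cite{Simp}. Put $L=\|s\|\to\infty$ and $v=s/L$. Then $|v|\leq C|\psi|$ and
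\begin{equation}\label{simpson}
\int\Tr(K_0v)+\int\!\!\int_0^L|e^{bv/2}(D''v)e^{-bv/2}|^2db\leq0 .
\end{equation}
So a subsequence of the $v$ converges weakly in $W^{1,2}_\loc$ and almost everywhere. Call the limit $v$ again. By dominated convergence, $\|v\|=1$ and $\int\Tr v=0$. By lower semicontinuity, it satisfies \eqref{simpson} with any finite upper limit, hence with $L=\infty$.

Let $(D''v)_{xy}$ be the block from the eigenspace with eigenvalue $y$ to that with eigenvalue $x$. Finiteness forces $(D''v)_{xy}=0$ for $x\geq y$. Thus $\db\Tr v^k=0$ for all $k$, and the eigenvalues $x_1<\dots<x_q$ are constant, with $q\geq2$. The projections $p_a$ onto the eigenvalues at most $x_a$ satisfy $(I-p_a)D''p_a=0$, so they define invariant subsheaves $S_a$. We have $v=x_qI-\sum_{a<q}(x_{a+1}-x_a)p_a$. The inner integral in \eqref{simpson} equals
\[
\sum_{x<y}\frac{|(D''v)_{xy}|^2}{y-x}=\sum_{a<q}(x_{a+1}-x_a)|D''p_a|^2 .
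\]
By Lemma \ref{CW}, \eqref{simpson} becomes $\sum_{a<q}(x_{a+1}-x_a)(\lambda\rk S_a-\deg S_a)\leq0$. This contradicts stability.
\end{proof}

Now let
\[
G=\bigoplus G_j,\qquad G_j=\tilde Q_j\otimes\cO(-jmY),
\]
with a smooth direct sum metric $H_G$. The integer $m$ is fixed by the following extension lemma.

\begin{lemma}\label{extend}
For large $m$ and all $j<k$, the following holds. If a smooth section $f$ of $\Hom(G_k,G_j)$ over $\Xo$ is bounded by a power of $|s_Y|^{-1}$, and $\db f$ extends smoothly to $\Xt$, then $f$ extends smoothly to $\Xt$.
\end{lemma}

\begin{proof}
Locally $f$ is the sum of a smooth section and a meromorphic one, by the Dolbeault lemma. The polar parts agree on overlaps. If they are not all zero, their leading term is a nonzero section of $\Hom(\tilde Q_k,\tilde Q_j)(aY)\otimes\cO_Y$ for some $a\geq m$. Filter $\cO_Y$ by the images of ideals $\cO(-Y')$ with $0\leq Y'\leq Y$. We obtain a nonzero section of $\Hom(\tilde Q_k,\tilde Q_j)(aY-Y')$ on a reduced component $Y_0$ of $Y$.

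Since $\dim Z\leq n-2$, the fibres of $\pi|_{Y_0}$ have positive dimension at every point. Along them $\cO(Y)$ has curvature $-\ot$. There are only finitely many $Y'$, so for large $m$ the bundle above is Griffiths negative along these compact fibres. By the maximum principle the section vanishes, a contradiction.
\end{proof}

Let $\cA$ be the set of smooth, strictly upper triangular $\alpha=(a,\phi)$ on $\Xt$ for which $D''_G+\alpha=(\db+a,\theta_G+\phi)$ is a Higgs bundle structure. Let $\cG$ be the group of smooth upper triangular automorphisms of $G$ over $\Xt$ whose diagonal blocks are positive constants. It acts on $\cA$ by $D''_G+g\cdot\alpha=g(D''_G+\alpha)g^{-1}$. A smooth splitting of $\tilde E$ identifies $(E,D'')$ over $\Xo$ with $(G,D''_G+\alpha_0)$. Here $\alpha_0\in\cA$, because passing from the $\tilde Q_j$ to the $G_j$ multiplies the entries above the diagonal by positive powers of $s_Y$.

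Call $\alpha$ \emph{normalized} if $\db^*a=0$ with respect to $\ot$ and $H_G$. Every $\alpha\in\cA$ can be normalized by a unipotent element of $\cG$. Indeed, if $\xi$ is supported on one superdiagonal, then $I+\xi$ changes that superdiagonal of $a$ by $-\db\xi$ and leaves the earlier ones unchanged. So Hodge theory can be applied to each superdiagonal in turn. If $\alpha\to0$ in $C^\infty$, the resulting element tends to $I$ in $C^\infty$. We assume that $\alpha_0$ is normalized, and define
\begin{gather*}
\cM=\{g\in\cG:\ g\cdot\alpha_0\text{ is normalized and }\sup|g\cdot\alpha_0|_{\ot,H_G}\leq1\},\\
\rho(H)=\inf_{g\in\cM}\int\md(H,g^*H_G),\qquad \rho_0=\int\md(H_\infty,H_G).
\end{gather*}
The set $\cM$ contains $\operatorname{diag}(c^{-1},\dots,c^{-l})$ for small $c>0$. The function $\rho$ is $1$-Lipschitz for the $L^1$ distance.

For $g\in\cM$, the pair $(a,\phi)=g\cdot\alpha_0$ is bounded and solves the elliptic system
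\[
\db a=-a\wedge a,\qquad \db^*a=0,\qquad \db\phi=-[a,\theta_G+\phi].
\]
Hence $\cM\cdot\alpha_0$ is bounded in $C^\infty(\Xt)$, and $|K_{g^*H_G}|\leq Cw$ uniformly in $g\in\cM$. Let $H$ be tame with $|K_H|\leq A$. By Lemma \ref{compare} and \eqref{barrier}, $P(\md(H,g^*H_G)+N\psi)\geq-A-C$. Lemma \ref{remove} then gives
\begin{equation}\label{sup}
\md(H,g^*H_G)\leq C\Big(1+A+\int\md(H,g^*H_G)\Big)+N|\psi|,
\end{equation}
with $C$ and $N$ independent of $H$ and of $g\in\cM$. Our task is therefore to bound $\rho$ along the flow. We first construct suitable initial metrics.

\begin{lemma}\label{approx}
Let $\alpha\in\cA$ and $0<\ep<\frac12$. There are a diagonal $g\in\cG$ and a tame metric $H'$ such that
\[
\sup|g\cdot\alpha|\leq1,\qquad \md(g^*H_G,H_G)\leq C|\log\ep|,\qquad \int\md(H',g^*H_G)\leq C,
\]
and such that, for the structure $D''_G+\alpha$ and all $k$,
\[
\int|K_{H'}|\leq C,\qquad \int\big(\tau_k(K_{H'})-\tau_k(\vl)\big)_+\leq\ep .
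\]
The constant $C$ is independent of $\ep$.
\end{lemma}

\begin{proof}
Put $\psi_\delta=(1-\chi_\delta)\psi$. Integrating $\frac12P\psi^2=\psi P\psi+|\pl\psi|^2$ against cutoffs shows that $\pl\psi\in L^2$. The measure $w\,d\mu$ is smooth on $\Xt$, so it gives the $3\delta$-neighbourhood of $Z$ mass $O(\delta^\gamma)$ for some $0<\gamma<1$. With \eqref{barrier} and \eqref{cut}, this gives $\int|P\psi_\delta|\leq C\delta^\gamma$.

By Lemma \ref{local}, applied on small balls in $\Xt\setminus Y$, the connection of $H_\infty$ grows at most like a power of $|s_Y|^{-1}$. Consider
\[
H^\delta=\bigoplus e^{-2jN\psi_\delta}H_j .
\]
Within distance $\delta$ of $Z$, the weights multiply the norm of a strictly upper triangular endomorphism by at most $|s_Y|^{2N}$. Fix $N$ large enough to absorb the powers of $|s_Y|^{-1}$ coming from $\omega$, $H_\infty$, its connection and $\pl\psi$. Then $|\alpha|$, $|\nabla\alpha|$ and $|\alpha||\theta_G|$, measured with $\omega$ and $H^\delta$, are bounded on $\Xo$ by $C\delta^{-C}$.

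Let $g=\operatorname{diag}(c^{-1},\dots,c^{-l})$ with $0<c<1$. It multiplies each entry of $\alpha$ by a positive power of $c$. So for the structure $D''_G+g\cdot\alpha$,
\[
K_{H^\delta}=\bigoplus(\lambda_j+2jNP\psi_\delta)I+O(c\,\delta^{-C}).
\]
Choose first $\delta$ and then $c$ to be sufficiently high powers of $\ep$, and put $H'=g^*H^\delta$. Since $|\psi_\delta|\leq|\psi|$, all the assertions follow.
\end{proof}

The next lemma identifies the possible limits.

\begin{lemma}\label{rigid}
Let $\alpha\in\cA$, and let $H$ be a tame metric on $(G,D''_G+\alpha)$. Suppose that either $\tau_k(K)\leq\tau_k(\vl)$ on $\Xo$ for all $k$, or $D''K=0$. Then there is $g\in\cG$ with $g\cdot\alpha=0$ and $g_*H=H_\infty$.
\end{lemma}

\begin{proof}
If $D''K=0$, then $K$ has constant eigenvalues and $He^{-tK}$ solves the flow. Compare it with $H'$ from Lemma \ref{approx}. Lemmas \ref{remove} and \ref{compare} give
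\[
t\,\tau_k(K)=\int\md_k(He^{-tK},H)\leq\int\md_k(He^{-tK},H')+C_\ep\leq t\big(\tau_k(\vl)+\ep\big)+C'_\ep .
\]
Let $t\to\infty$ and then $\ep\to0$. This reduces the second case to the first.

In the first case $K\leq\lambda_1I$. The inclusion $f:(G_1,H_1)\to(G,H)$ has $D''f=0$. So \eqref{bochner} gives
\[
P|f|^2=|D'f|^2+\langle(\lambda_1I-K)f,f\rangle,\qquad\text{and hence}\qquad P\log|f|^2\geq0 .
\]
Both metrics are tame, so the last inequality holds on $X$ by Lemma \ref{remove}. Thus $|f|$ is constant, and it follows that $D'f=0$ and $Kf=\lambda_1f$. The eigenprojections of $f^\dagger f$ are killed by $\cD$. By Lemma \ref{CW} they define subsheaves of $Q_1$ of slope $\lambda_1$. Stability forces $f^\dagger f$ to be a constant scalar.

Since $\cD f=0$, the orthogonal complement of $G_1$ is a Higgs subbundle over $\Xo$. It is isomorphic to $G/G_1$ with the quotient metric, which is tame. We have removed the $\rk Q_1$ largest eigenvalues of $K$, all equal to $\lambda_1$, so the hypothesis passes to the quotient. By induction we obtain an isometric isomorphism of Higgs bundles
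\[
g:(G,D''_G+\alpha,H)\longrightarrow(G,D''_G,H_\infty)
\]
over $\Xo$, upper triangular with positive constants on the diagonal. By tameness it is bounded by a power of $|s_Y|^{-1}$. Its entries satisfy $\db g_{jk}=\sum_{j\leq p<k}g_{jp}a_{pk}$. Lemma \ref{extend} and induction on $k-j$ show that $g$ is smooth on $\Xt$, so $g\in\cG$.
\end{proof}

We can now prove the gap property described in the introduction.

\begin{lemma}\label{gap}
Let $H^{(\nu)}(t)$, $|t|\leq1$, be a sequence of tame solutions on $E$ with $|K|\leq A$, such that $\rho(H^{(\nu)}(0))$ is bounded. Suppose that either $\tau_k(K)\leq\tau_k(\vl)+o(1)$ at $t=0$ for all $k$, or $\int_{-1}^1\|D''K\|^2dt\to0$. Then along a subsequence there are $g_\nu\in\cM$ with
\[
g_\nu\cdot\alpha_0\to0\ \text{ in }C^\infty(\Xt),\qquad (g_\nu)_*H^{(\nu)}(0)\to H_\infty\ \text{ in }C^\infty_\loc(\Xo)\text{ and in }L^1 .
\]
In particular, $\limsup\rho(H^{(\nu)}(0))\leq\rho_0$ along this subsequence.
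\end{lemma}

\begin{proof}
Choose $g'_\nu\in\cM$ attaining $\rho(H^{(\nu)}(0))$ to within $1$. By \eqref{sup} and the bound on $K$,
\[
\md\big((g_\nu')_*H^{(\nu)}(t),H_G\big)\leq C|\psi|\qquad\text{for }|t|\leq1 .
\]
Pass to a subsequence with $g'_\nu\cdot\alpha_0\to\alpha$ in $C^\infty(\Xt)$. The corresponding holomorphic structures have local holomorphic frames that converge smoothly. Indeed, by triangularity such frames are found by solving finitely many $\db$-equations in succession. By Lemma \ref{local}, a further subsequence of $(g'_\nu)_*H^{(\nu)}(t)$ converges in $C^\infty_\loc(\Xo\times(-1,1))$. At $t=0$ it also converges in $L^1$, by dominated convergence.

The limit at $t=0$ is a tame metric on $(G,D''_G+\alpha)$ that satisfies one of the hypotheses of Lemma \ref{rigid}. Let $g$ be the element given by that lemma. Then $gg'_\nu\cdot\alpha_0\to0$ in $C^\infty(\Xt)$. Normalize these by elements $k_\nu\to I$, and put $g_\nu=k_\nu gg'_\nu$. For large $\nu$ it lies in $\cM$, and the stated convergence holds.
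\end{proof}

\begin{proof}[Proof of Proposition \ref{central}]
Apply Lemma \ref{approx} to $\alpha_0$. A constant diagonal $g$ preserves normalization, so $g\in\cM$ and $\rho(H')\leq C$. Let $H^\ep(t)$ be the solution starting from $H'$. By Proposition \ref{exist}, there are $A$ and $M>\rho_0$, independent of $\ep$, such that
\[
\rho(H^\ep(2))\leq M,\qquad\text{and}\qquad |K|\leq A,\quad \tau_k(K)\leq\tau_k(\vl)+C\ep\quad\text{for }t\geq1 .
\]
Also $\int\md(H^\ep(1),H_G)\leq C|\log\ep|$. If $E$ is locally free, then $H^\ep(1)$ is smooth on $X$, and Lemmas \ref{remove} and \ref{compare} bound $\sup\md(H^\ep(1),H_0)$ by $C|\log\ep|$. This proves (b).

We claim that for some $\ep$ the function $\rho(H^\ep(t))$ stays below $M+1$ for all $t\geq2$. If not, then by continuity there are $\ep_\nu\to0$ and $t_\nu>2$ with $\rho(H^{\ep_\nu}(t_\nu))=M+1$. The solutions $H^{\ep_\nu}(t_\nu+t)$ satisfy the first alternative of Lemma \ref{gap}. That lemma gives $M+1\leq\rho_0$, a contradiction.

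Now let $H(t)$ be any solution as in Proposition \ref{exist}. Its $L^1$ distance to the solution just found is nonincreasing, so $\rho(H(t))$ is bounded for $t\geq1$. By \eqref{var}, $(\pl_t-P)|K|^2=-2|D''K|^2$. Since $K$ is bounded, integration against $\chi_\delta$ gives
\[
\int_1^\infty\|D''K\|^2dt<\infty .
\]
So the second alternative of Lemma \ref{gap} applies to $H(t_\nu+t)$ for every sequence $t_\nu\to\infty$.

Metrize the convergence in that lemma by a distance that includes the $L^1$ distance as a summand. Choose $g_t\in\cM$ minimizing, to within $1/t$, the distance from $(g\cdot\alpha_0,g_*H(t))$ to $(0,H_\infty)$. This distance is bounded, and it tends to zero by Lemma \ref{gap}. Estimate \eqref{sup} then gives $\md((g_t)_*H(t),H_G)\leq C|\psi|$. This proves (a), and completes the proofs of Theorems \ref{main} and \ref{sheaf}.
\end{proof}

\end{document}
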